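\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\en}{\mathfrak e}
\newcommand{\rst}{\mathring{Ric}}
\newcommand{\pin}{\psi_{\mathrm{in}}}
\newcommand{\pout}{\psi_{\mathrm{out}}}
\newcommand{\nn}[1]{\left\|#1\right\|}

\begin{document}

\title{Stable singularities of fourth order curvature flows\\ on every compact four-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that on every compact four-manifold, the gradient flow of the $L^2$ norm of the curvature becomes singular in finite time for a nonempty open set of initial metrics. The same holds for all the four-dimensional gradient flows introduced by Bour. No symmetry is assumed, and any given metric can be moved into this open set by a modification inside an arbitrarily small ball.

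The singularity is a neck pinch along a copy of $S^3/Q_8$, modelled on a quotient of the Schwarzschild metric. The proof shows that, if the flow remained smooth, a neck surrounded by negative scalar curvature would satisfy an excess decay estimate at all scales, and would therefore have radius zero.
\end{abstract}

\section{Introduction}

On a compact four-manifold $M$ without boundary, let $\F_{Rm}$, $\F_W$, $\F_{\rst}$ and $\F_R$ be the squared $L^2$ norms of the Riemann, Weyl, traceless Ricci and scalar curvatures. We use the norms of \cite{Bou}, so that $|Rm|^2=\frac14R_{ijkl}R^{ijkl}$. For $\alpha>0$, Bour considered the functional
\[
\F^\alpha=(1-\alpha)\F_W+\frac\alpha2\F_{\rst}=\F_W+\frac{\alpha}{24}\F_R-8\pi^2\alpha\chi(M)
\]
and its gradient flow
\begin{equation}
\partial_tg=-2\nabla\F^\alpha(g),\qquad g(0)=g_0.\tag{$E^\alpha$}
\end{equation}
It has a maximal solution on an interval $[0,T)$, $T>0$. For $\alpha=1$ this is the gradient flow of $\F_{Rm}$, or $L^2$ curvature flow, studied by Streets \cite{Str08}. These flows are meant to deform a metric towards a critical one, and the first question about them is whether $T=\infty$. Bour obtained the following alternative.

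\begin{thm}[Bour, {\cite[Theorem 1.11]{Bou}}]
Let $0<\alpha<1$. Assume that $g_0$ has positive Yamabe constant and that $\F^\alpha(g_0)\le8\pi^2(1-\alpha)\chi(M)$. Then either $T=\infty$ and the flow subconverges to a critical metric, or the curvature is unbounded and a sequence of rescalings converges to a complete non-flat manifold which is scalar-flat and Bach-flat.
\end{thm}

He then excluded the second case under a stronger pinching. Streets proved that the curvature of the $L^2$ flow blows up at any finite singular time \cite{Str13a}, and that in dimension four this happens by concentration of energy or near collapsed points \cite{Str16}. He gave examples of finite time singularities in dimensions $n\ge5$, and conjectured long time existence for $n\le3$, and for $n=4$ when the energy is below a universal constant \cite{Str13b}. Lai recently applied the flow to the topology of four-manifolds, in a regime where singularities can be excluded \cite{Lai}.

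All these four-dimensional results concern ways to avoid or to constrain singularities, and we know of no published example of one. Other energy-critical flows point in both directions. The harmonic map flow of surfaces can blow up in finite time \cite{CDY}, whereas the four-dimensional Yang--Mills flow, which is the model for Streets' conjectures, never does \cite{Wal}. For the Calabi flow, a singularity has recently been announced in complex dimension ten \cite{OAI}.

A single example would leave two hopes open: that the flow is smooth on suitable manifolds, and that it is smooth for generic initial metrics. We show that both fail. In this respect our result is similar to the theorem of Neves for Lagrangian mean curvature flow \cite{Nev}.

The paper is organized as follows. The results are stated in the rest of this introduction. Section 2 contains elliptic estimates on necks, and Section 3 shows that necks persist along the flow. In Section 4 we prove weighted energy estimates, and in Section 5 the decay of the excess. The main theorems are proved in Section 6. Two technical lemmas are postponed to Section 7.

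\subsection{General results}

\begin{thm}\label{thm:main}
Let $M$ be any compact four-manifold and let $\alpha>0$. The set of metrics $g_0$ for which $(E^\alpha)$ becomes singular in finite time has nonempty interior in the $C^\infty$ topology.

More precisely, given a metric $\bar g$, an open ball $D\subset M$ and $T_0>0$, there is a metric equal to $\bar g$ outside $D$ which has a neighbourhood on which $T\le T_0$.
\end{thm}

The initial metrics are explicit. Let $\Gamma$ be a finite group of unit quaternions of order at least four, and let $(\Sigma,g_\Sigma)$ be the round quotient $S^3/\Gamma$. Assume that $M$ contains $N_3$, where $N_a=\Sigma\times[-a,a]$. Fix an even cut-off function $\zeta$, equal to $1$ on $[-2,2]$ and supported in $(-3,3)$. On $N_3$, let
\begin{equation}\label{eq:data}
g^{\lambda_0}=ds^2+\bigl(\kappa^{-2}\sinh^2(\kappa s)+\lambda_0^2\zeta(s)\bigr)g_\Sigma ,
\end{equation}
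and extend this metric to $M$ in any way that does not depend on $\lambda_0$. For $\lambda_0=0$ it is an orbifold metric $g^0$, hyperbolic near its two cone points. For $\lambda_0>0$ the two points are joined by a neck of radius $\lambda_0$.

\begin{thm}\label{thm:neck}
Let $\alpha>0$, and let $\kappa>0$ be small enough in terms of $\alpha$ and $\Gamma$. Fix the extension and $T_0>0$. For every small enough $\lambda_0>0$, the metric $g^{\lambda_0}$ has a neighbourhood in which every solution of $(E^\alpha)$ has the following properties.
\begin{enumerate}
\item The maximal time satisfies $T\le T_0$.
\item The curvature stays bounded on $M\smallsetminus N_1$.
\item There are $t_i\to T$, $p_i\in N_1$ and $\lambda_i\to0$ such that $(M,\lambda_i^{-2}g_{t_i},p_i)$ converges in the pointed $C^2$ topology to the Schwarzschild quotient $\bigl(\Sigma\times\R,\cosh^2\!\tau\,(d\tau^2+g_\Sigma)\bigr)$.
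\end{enumerate}
\end{thm}

Theorem \ref{thm:main} follows because $S^3/Q_8$, where $Q_8$ is the quaternion group, embeds in $\R^4$. The choice of a nontrivial group is essential to our proof. A neck with cross-section $S^3$ can travel along the two sheets that it joins, and the energy gives no bound on its speed. A neck with cross-section $S^3/\Gamma$ is pinned at the cone points.

Here is the outline of the argument. Suppose that, at some scale $r$ much larger than the neck radius $\lambda$, the scalar and Weyl curvatures are close to constants on each side of the neck, with $R<0$. In the energy relative to these constants, the neck contributes a positive multiple of $-R\lambda^2$. Because this term has the right sign, the dissipation is small during a time of order $r^4$. At a time of small dissipation, two things happen. The curvature is even closer to constants at a smaller scale, and $\lambda$ is tiny, because a stationary neck needs the mean of $R$ to vanish at its centre. The step can therefore be repeated. The successive times form a convergent sequence along which $\lambda\to0$.

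The iteration follows the classical excess decay scheme of De Giorgi and Campanato. Playing a thin neck against the available energy to force finite time blow-up is an idea used by Topping for harmonic maps \cite{Top}. The mass term is of the kind that appears in the gluing theory of Gursky and Viaclovsky \cite{GV}.

\subsection{Applications}

Singular behaviour cannot be excluded by any hypothesis on the large scale geometry of the initial metric.

\begin{cor}\label{cor:dense}
For each $\alpha>0$ there is a constant $E_0$ with the following property. For every compact Riemannian four-manifold $(M,\bar g)$ and every $\epsilon>0$, there is a nonempty open set of metrics $g_0$ on $M$ such that $T<\epsilon$,
\[
d_{GH}(g_0,\bar g)<\epsilon\qquad\text{and}\qquad\F_{Rm}(g_0)<\F_{Rm}(\bar g)+E_0 .
\]
\end{cor}

The four-dimensional part of Streets' conjecture fails as well, even for generic initial metrics.

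\begin{cor}\label{cor:small}
For every $\epsilon>0$ and every large enough $k$, the manifold $(S^3/\mathbb Z_k)\times S^1$ carries a nonempty open set of metrics with $\F_{Rm}<\epsilon$ whose $L^2$ curvature flow becomes singular in finite time.
\end{cor}

Our method says nothing about the three-dimensional conjecture, and we do not determine the blow-up rate.

\section{Necks}

We write $\Delta=\mathrm{tr}\,\nabla^2$, which is opposite to the convention of \cite{Bou}. Constants $c,C$ depend only on $\alpha$ and $\Gamma$, and also on $g^0$ once it has been fixed. We write $a\approx b$ for $ca\le b\le Ca$.

Decompose $Rm=W+Z+S$, where $Z$ is the traceless Ricci part and $S=\frac R{24}g\wedge g$. Let
\[
\Phi=W+S,\qquad\Phi^\alpha=W+\alpha S,\qquad\en=\langle\Phi^\alpha,Rm\rangle=|W|^2+\frac\alpha{24}R^2 .
\]
Thus $\F^\alpha$ differs from $\int\en\,dv$ by a constant. The velocity of the flow is
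\[
h=-2\nabla\F^\alpha=-2\B W-\frac\alpha6\bigl(\nabla^2R-\Delta R\,g-R\,\rst\bigr).
\]
Here $\B W$ is the Bach tensor, and the operator $\B$ is a nonzero multiple of $W\mapsto(\nabla^k\nabla^l+\frac12Ric^{kl})W_{ikjl}$. This operator is conformally covariant, and $\B W=2\B W^+=2\B W^-$ \cite{Der}. Therefore
\begin{equation}\label{eq:system}
\Delta R=\frac2\alpha\,\mathrm{tr}\,h,\qquad 4\B W^\pm+\frac\alpha6\bigl(\nabla^2R-\Delta R\,g-R\,\rst\bigr)=-h .
\end{equation}
We regard the left-hand sides as a linear second order operator $\LL$ applied to $\Phi$, so that $|\LL\Phi|\le C|h|$. Its symbol is injective, because $W^\pm(\xi,\cdot,\xi,\cdot)=0$ with $\xi\ne0$ forces $W^\pm=0$.

The variation of $Rm$ in a direction $k$ is $\D k+Rm*k$, where $\D k$ is linear in $\nabla^2k$. Along the flow, for any fixed function $\omega$,
\begin{equation}\label{eq:var}
\frac d{dt}\int\omega\,\en\,dv=-\frac12\int\omega|h|^2dv+2\int\bigl\langle[\D^*,\omega]\Phi^\alpha,h\bigr\rangle dv .
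\end{equation}

We use two properties of $\Gamma$. It fixes no nonzero vector of $\R^4$, and every point of $\Sigma$ lies on a noncontractible loop of length at most $\pi/2$. On $\Sigma\times\R$, let
\[
g_c=d\tau^2+g_\Sigma,\qquad\rho=\lambda\cosh\tau,\qquad g_\lambda=\rho^2g_c .
\]
The metric $g_\lambda$ has $\Phi=0$. It can be written $(1+\lambda^2/4|x|^2)^2dx^2$ on $(\R^4\smallsetminus0)/\Gamma$.

\begin{defn}
A metric $g$ on $M$ has an \emph{$\eta$-neck of radius $\lambda\le\eta$} if $N_2$ can be identified with $\{\rho\le2\}\subset\Sigma\times\R$ in such a way that $\rho=|s|$ on $N_2\smallsetminus N_1$ and
\[
\rho^j|\nabla^j(g-g_\lambda)|_{g_\lambda}\le\eta\qquad\text{for }0\le j\le m,
\]
where $\nabla$ is the connection of $g_\lambda$. The sets $\{\tau>0\}$ and $\{\tau<0\}$ are its \emph{sides}.
\end{defn}

Set $\theta=99/100$ and $A_\tau=\Sigma\times[\tau-1,\tau+1]$. We fix $m\ge40$ so large that, by interpolation, on $\Sigma\times\{\tau\}$ and for $j\le20$,
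\begin{equation}\label{eq:interp}
\rho^{j+2}|\nabla^j\Phi|\le C\nn{\Phi}_{L^2(A_\tau)}^\theta,\qquad\rho^{j+4}|\nabla^jh|\le C\bigl(\rho^2\nn h_{L^2(A_\tau)}\bigr)^\theta .
\end{equation}
Since the symbol of $\LL$ is injective, we also have the interior estimate
\begin{equation}\label{eq:ell}
\nn{\nabla^2f}_{L^2(A_\tau)}\le C\nn{\LL f}_{L^2(A'_\tau)}+C\rho^{-2}\nn f_{L^2(A'_\tau)},
\end{equation}
where $A'_\tau$ is a slightly larger piece. The number $\eta$ is small, and it is fixed once the proofs of this section and of Section 3 apply.

\begin{prop}\label{prop:liouville}
Let $g$ be a metric on $\Sigma\times\R$ with $\Phi=0$. If $e^{-2\tau}g$ is $C\eta$-close to $g_c$ in $C^{20}$, then $g$ is isometric to the flat cone. If $\cosh^{-2}\!\tau\,g$ is $C\eta$-close to $g_c$ in $C^{20}$, then $g$ is isometric to some $g_\lambda$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:chart} with $w=0$, we can write $g=u^2g_c$ after a diffeomorphism. The function $u$ is positive and solves $\Delta_{g_c}u=u$. By B\^ocher's theorem, $u=ae^\tau+be^{-\tau}$ with $a,b\ge0$. The behaviour of $g$ at the two ends decides whether one of these coefficients vanishes.
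\end{proof}

The next estimate shows that $\Phi$ does not concentrate at the neck unless $h$ is large.

\begin{prop}\label{prop:decay}
If $g$ has an $\eta$-neck and $3s\le r\le1$, then
\[
\nn\Phi_{L^2(\rho\le s)}\le C\,\frac sr\Bigl(\nn\Phi_{L^2(\rho\le r)}+r^2\nn h_{L^2(\rho\le r)}\Bigr).
\]
\end{prop}
\begin{proof}
By summing a geometric series, it suffices to bound the maximum of $\frac r{\rho(\tau)}\nn\Phi_{L^2(A_\tau)}$ over $\rho(\tau)\le r/3$ by a multiple of the bracket. Suppose that this fails along a sequence of $\eta_i$-necks with $\eta_i\to0$. The maximum is then attained at $\tau_i$ with $\rho(\tau_i)/r_i\to0$.

Rescale so that $\rho(\tau_i)=1$, and divide $\Phi$ by its norm on $A_{\tau_i}$. By \eqref{eq:system} and \eqref{eq:ell}, a subsequence converges strongly in $L^2_{loc}$. The limit is a nonzero solution $(R,W)$ of $\LL(R,W)=0$ on the flat cone or on some $g_\lambda$, and it is bounded by $C/\rho$.

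The function $R$ is harmonic and $O(1/\rho)$, so it vanishes. Hence $\B W^\pm=0$. Lift to $\R^4\smallsetminus0$ and use conformal covariance. In the Euclidean metric we obtain
\[
\partial^k\partial^lW^\pm_{ikjl}=0,\qquad|W|\le C(|x|^{-1}+|x|^{-3}).
\]
As a distribution on $\R^4$, $\partial^k\partial^lW^\pm_{ikjl}$ therefore has the form $c_{ij}\delta_0+c_{ijk}\partial_k\delta_0$. It is symmetric and divergence free. So $c_{ij}=0$, and $c_{ijk}$ is symmetric in $(i,j)$ and skew in $(i,k)$, hence zero. Thus $W^\pm$ solves a constant coefficient system with injective symbol on all of $\R^4$, and tends to zero at infinity. It vanishes, which is a contradiction.
\end{proof}

We say that $g$ satisfies $(M_{K,r})$ if
\[
\nn\Phi_{L^2(\rho\le s)}\le Ks^2\qquad\text{for all }s\in[r,1].
\]
Under this condition the metric has an accurate expansion, with an essentially nonnegative mass.

\begin{prop}\label{prop:expansion}
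Let $K\ge1$, and let $r$ be small in terms of $K$. Assume that $g$ has an $\eta$-neck of radius $\lambda\le r^2$ and satisfies $(M_{K,r})$. Then each side carries a chart $x$ with values in $\R^4/\Gamma$, defined for $r^{6/5}\le|x|\le r^{4/5}$, such that $|x|\approx\rho$ and
\[
|x|^j\Bigl|\partial^j\Bigl(g-\bigl(1+\mu|x|^{-2}\bigr)^2dx^2\Bigr)\Bigr|\le C_K\max(|x|,r)^{19/10}\qquad(j\le4).
\]
The constant $\mu$ satisfies $c\lambda^2-r^{19}\le\mu\le C\lambda^2+r^{19}$.
\end{prop}
\begin{proof}
Let $a=\max(\lambda,r^{10})$, and consider the part $\{a\le\rho\le e^{-10}\}$ of the side $\tau\geq0$. By \eqref{eq:interp}, the scale invariant $C^{20}$ norm of $\Phi$ is at most $w=C_K\max(\rho,r)^{2\theta}$.

Apply Lemma \ref{lem:chart} to $\rho^{-2}g$, and pass from the cylinder to a Euclidean coordinate $y$. This gives
\[
g=V^2(dy^2+k),\qquad k=O(w),\qquad|y|V=(1+O(\eta))\rho
\]
on an annulus $s_0\le|y|\le s_1$. We dilate $y$ so that $s_0=a$, and then $V\approx1$ on the inner sphere. The formula for the scalar curvature of a conformal metric gives
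\begin{equation}\label{eq:V}
\Delta_yV=O\bigl(wV|y|^{-2}\bigr),
\end{equation}
with the corresponding bounds on six derivatives. Moreover $|y|\partial_{|y|}\log V=\tanh\tau-1+O(\eta)$. Hence, up to a bounded factor, $V$ grows or decays at most like a power $|y|^{C\eta}$.

Let $\bar V(s)$ be the mean of $V$ over $\{|y|=s\}$, and let $\nu=-\frac12s_0^3\bar V'(s_0)$. Then $|\nu|\le Ca^2$. If $a=\lambda$, the inner sphere is at the centre of the neck, where $\tanh\tau=O(\eta)$, so $\nu\approx\lambda^2$. Integrating \eqref{eq:V},
\[
\bar V'(s)=-2\nu s^{-3}+O(w\bar V/s).
\]
Dividing by $\bar V$ and integrating again shows that $\log\bar V$ is bounded. The bound is independent of $K$ on $\{\rho\le r^{3/4}\}$, where $\int w\,ds/s=o(1)$. It follows that
\[
\bar V=v_0+\nu s^{-2}+O\bigl(w\log(1/r)\bigr),\qquad v_0\approx1 .
\]

The function $|y|(V-\bar V)$ contains only spherical harmonics of degree at least two. Let $\varphi$ be its $L^2(\Sigma)$ norm, as a function of $\log s$. By \eqref{eq:V}, $\varphi''\ge9\varphi-C_Ksw$ in the weak sense. Since $1+2\theta<3$, the maximum principle gives
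\[
\varphi/s\le C_K\bigl(w+s^2+(a/s)^4\bigr).
\]
For $s\ge cr^{6/5}$ the right-hand side is at most $C_Kw$. Interior estimates for \eqref{eq:V} turn these bounds into $C^4$ bounds for $V-v_0-\nu|y|^{-2}$. We conclude by setting $x=v_0y$ and $\mu=v_0\nu$.
\end{proof}

\section{Persistence of necks}

\begin{prop}\label{prop:persist}
Let $\kappa$ be small enough, and fix the extension of \eqref{eq:data}. There is $t_*>0$ such that the following holds whenever $\lambda_0$ is small and $g_0$ is close enough to $g^{\lambda_0}$. For $t<\min(T,t_*)$, the metric $g_t$ has an $\eta$-neck, and
\begin{equation}\label{eq:outer}
\nn{g_t-g^0}_{C^m(M\smallsetminus N_{1/2})}\le\eta .
\end{equation}
Moreover, writing $\rho_t$ for the function $\rho$ of this neck, there are functions $\ell_t\approx\rho_t$ on $N_1$, locally Lipschitz in $t$, such that
\begin{equation}\label{eq:loop}
|\partial_t\log\ell_t(y)|\le C\sup\bigl\{|h|(z):\rho_t(y)/10\le\rho_t(z)\le2\rho_t(y)\bigr\},\qquad|\partial_t\ell_t^4|\le C .
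\end{equation}
\end{prop}
\begin{proof}
On $N_2$, the metric $g^{\lambda_0}$ has
\begin{equation}\label{eq:initial}
W=0,\qquad R=-12\kappa^2\,\frac{\sinh^2(\kappa s)}{\sinh^2(\kappa s)+\kappa^2\lambda_0^2}.
\end{equation}
For small $\kappa$ and $\lambda_0$ it has an $\eta/2$-neck, and $\rho^{j+2}|\nabla^jRm|\le C$ for $j\le m+20$. The same is true of all $g_0$ close enough to it, and we may also assume that $|\Phi_{g_0}|\le13\kappa^2$ on $N_2$.

We argue by continuity. Assume that the metrics have $\eta$-necks and satisfy \eqref{eq:outer} on $[0,t]$. We must show that both properties hold at time $t$ with $\eta/2$.

\medskip
\noindent1) For $y\in N_1$, let $\ell(y)$ be the infimum of the lengths of the loops at $y$ which are noncontractible in $N_2$. The level set of $\rho$ through $y$ contains such a loop of length less than $1.6\rho(y)$, and the ball of radius $c\rho(y)$ contains none. So $\ell\approx\rho$.

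Since $|\nabla\rho|\le1+\eta$, a loop at $y$ of length at most $1.6\rho(y)$ stays in $\{\rho(y)/10\le\rho\le1.9\rho(y)\}$. This gives the first bound in \eqref{eq:loop}. The second follows from $|h|\le C\rho^{-4}$. In particular, the neck radius satisfies $\lambda_t\le C(\lambda_0+t^{1/4})$.

\medskip
\noindent2) Let $y\in N_{3/4}$ and $r=\rho_t(y)$. By \eqref{eq:loop}, $\rho\approx r$ on the ball $B_{g_t}(y,cr)$ at all times in $[t-cr^4,t]\cap[0,t]$. Lemma \ref{lem:smooth} then gives
\begin{equation}\label{eq:higher}
\rho^{j+2}|\nabla^jRm|\le C\qquad\text{for }j\le m+10 ,
\end{equation}
with $C$ independent of $\kappa$ and of the extension. Outside $N_{3/4}$, the same lemma and \eqref{eq:outer} bound these derivatives in terms of $g^0$.

Consequently, for each $a\in(0,1/2]$ and $t\le ca^4$, the $C^{m+4}$ norm of $g_t-g_0$ on $M\smallsetminus N_a$ is at most $C_at$. This improves \eqref{eq:outer}. Applying \eqref{eq:var} with a cut-off function equal to $1$ on $N_1$ and supported in $N_2$, we also get
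\[
\int_{N_1}\en\,dv_{g_t}\le C\kappa^4+C(g^0)\,t .
\]

\medskip
\noindent3) Suppose that no choice of $\kappa$, $t_*$ and $\lambda_0$ improves the neck. We then obtain metrics $g_i$ with $\eta$-necks of radius tending to zero, but with no $\eta/2$-necks. By 2), we can arrange that they satisfy \eqref{eq:higher}, that $\int_{N_1}\en\,dv\to0$, and that they converge in $C^{m+4}$ to $ds^2+s^2g_\Sigma$ on each $N_2\smallsetminus N_a$.

Let $y_i$ be any points with $\rho(y_i)\to0$. By \eqref{eq:higher}, a subsequence of $(\rho(y_i)^{-2}g_i,y_i)$ converges in $C^{m+4}$, up to diffeomorphisms. The limit satisfies the hypotheses of Proposition \ref{prop:liouville}. It is some $g_\lambda$ if $\rho(y_i)/\lambda_i$ stays bounded, and the flat cone otherwise.

So $N_2$ consists of one central piece, which is $o(1)$-close to an arbitrarily long part of some $g_\lambda$, and of two chains of annuli, each $o(1)$-close at its own scale to an annulus of the flat cone. On overlaps, the identifications differ by maps which are $o(1)$-close to isometries of the cone, and these isometries preserve the distance to the vertex. We compose the identifications successively with these isometries and interpolate, as in the usual patching of necks \cite{Ham}. This produces an $o(1)$-neck, a contradiction.
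\end{proof}

From now on $\kappa$ and $g^0$ are fixed, $g_t$ is a solution as in Proposition \ref{prop:persist}, and all times are less than $\min(T,t_*)$. For each $t$ we choose an $\eta$-neck of $g_t$, of radius $\lambda_t$. The constants below do not depend on $\lambda_0$ or on the solution.

\section{Weighted energy estimates}

Fix a smooth positive nonincreasing function $\varpi$, with $\varpi(y)=1$ for $y\le1$ and $\varpi(y)=y^{-5}$ for $y\ge2$. Fix also a cut-off function $\zeta_0$, equal to $1$ on $N_1$ and supported in $N_2$. For a metric with a neck and $r\le1/10$, let
\[
\omega_r=\varpi(\rho/r)\,\zeta_0 .
\]
Given $t_0$ and $r$, we call $J=[t_0,t_0+c_0r^4]$ a \emph{window}, where $c_0$ is a small constant. On $J$ we denote by $\omega$ the weight $\omega_r$ of $g_{t_0}$, which does not depend on time.

By \eqref{eq:loop}, $\max(\rho_t,r)\approx\max(\rho_{t_0},r)$ on $J$. So $\omega$ is comparable to the weight $\omega_r$ of $g_t$. On $\{\rho_{t_0}\ge r\}$, the bounds $|\nabla^jh|\le C\rho^{-4-j}$ show that the metrics remain uniformly equivalent in $C^2$ at scale $\rho$. Hence $|\nabla^j\omega|\le C\rho^{-j}\omega$ on $N_1$ for $j=1,2$, and $\nabla\omega$ is supported in $\{\rho\ge cr\}$.

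Let $f$ be a section of the same bundle as $\Phi$, bounded in $C^2$ outside $N_{1/2}$. We interpolate $\nabla f$ between $f$ and $\nabla^2f$ on each $A_\tau$, apply \eqref{eq:ell}, and sum. For every $\beta>0$ this gives
\begin{equation}\label{eq:comm}
\Bigl|\int\bigl\langle[\D^*,\omega]f^\alpha,h\bigr\rangle dv\Bigr|\le\beta\int\omega\bigl(|h|^2+|\LL f|^2\bigr)dv+C_\beta r^{-4}\int\omega|f|^2dv+C_\beta r^5 .
\end{equation}
The last term accounts for the region where $\rho\approx1$.

\begin{prop}\label{prop:plain}
For $t\in J$,
\[
\int\omega|\Phi|^2dv_{g_t}+\int_{t_0}^t\!\int\omega|h|^2\,dv\,dt\le C\int\omega|\Phi|^2dv_{g_{t_0}}+Cr^9 .
\]
\end{prop}
\begin{proof}
Combine \eqref{eq:var} with \eqref{eq:comm} for $f=\Phi$, and apply Gronwall's lemma.
\end{proof}

We now refine this estimate by subtracting constants from $\Phi$. An \emph{$r$-chart} consists of one chart $x$ with values in $\R^4/\Gamma$ on each side of the neck, such that $|x|\approx\rho$ and
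\begin{equation}\label{eq:rchart}
|x|^j|\partial^j(g-dx^2)|\le r^{3/2}\quad(j\le4)\qquad\text{for }\tfrac14r^{11/10}\le|x|\le4r^{9/10}.
\end{equation}
Let $\pin$ be a radial cut-off function which increases from $0$ to $1$ on $[\frac12r^{11/10},r^{11/10}]$. Let $\pout$ decrease from $1$ to $0$ on $[r^{9/10},2r^{9/10}]$, and set $\psi=\pin\pout$.

A \emph{reference tensor} $Q$ is given on each side by a constant $\Gamma$-invariant curvature tensor $\hat W+\hat S$, with Weyl part $\hat W$, no traceless Ricci part, and scalar curvature $\hat R$. We require that
\begin{equation}\label{eq:adm}
|\hat W|\le1,\qquad\hat R\in I:=[-24\kappa^2,-6\kappa^2].
\end{equation}
The two sides may have different constants.

\begin{defn}
A metric with an $\eta$-neck of radius $\lambda$ has \emph{excess at most $\epsilon$ at scale $r$}, relative to an $r$-chart and a reference tensor $Q$, if
\[
\lambda\le r^{5/2}\qquad\text{and}\qquad\int\omega_r|\Phi-\psi Q|^2dv\le\epsilon^2r^4 .
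\]
\end{defn}

We will always have $r^{1/50}\le\epsilon\le1$. So an error $O(r^{41/10})$ is negligible compared with $\epsilon^2r^4$, even if its constant depends on $K$. This applies in particular to the contribution of the set where $\psi\ne1$ to $\int\omega_r|Q|^2dv$, which is $O(r^{44/10}+r^{41/10})$.

\begin{prop}\label{prop:relative}
There is a constant $C_1$ such that the following holds for every $K$ and all $r$ small in terms of $K$. Let $r^{1/50}\le\epsilon\le1$. Assume that $g_{t_0}$ has excess at most $\epsilon$ at scale $r$, and that $g_t$ satisfies $(M_{K,r})$ for $t\in J$. Keep the chart and $Q$ fixed in time. Then for $t\in J$ we have $|x|\approx\rho_t$, the bound \eqref{eq:rchart} holds with $2r^{3/2}$, and
\[
\int\omega|\Phi-\psi Q|^2dv_{g_t}+\lambda_t^2+\int_{t_0}^t\!\int\omega|h|^2\,dv\,dt\le C_1\epsilon^2r^4 .
\]
\end{prop}

We will need the following Pohozaev type identity. It allows us to cut $Q$ off near the neck without creating a source term. For a constant curvature tensor $P$ on $\R^4$ and a function $\phi$, define the linear form
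\[
Y_{\phi,P}(H)=\frac14\Bigl(\phi+\frac12x^p\partial_p\phi\Bigr)P^{ijkl}H_{ijkl}-\frac14x^p\partial_i\phi\,P^{ijkl}H_{pjkl}.
\]

\begin{lem}\label{lem:poho}
For the Euclidean metric, $\D^*Y_{\phi,P}=0$. Suppose moreover that $\phi$ is radial and goes from $0$ to $1$ across an annulus $A\subset\R^4/\Gamma$, and that $P$ has Ricci tensor $\frac14R_P\,dx^2$. If $H=-\nabla^2(\mu|x|^{-2})\wedge dx^2$, then
\[
\int_AY_{\phi,P}(H)\,dx=\frac12R_P\,\mu\,\mathrm{Vol}(\Sigma).
\]
\end{lem}
\begin{proof}
Let $H=\D k$ with $k$ compactly supported. The second Bianchi identity gives $P^{ijkl}\partial_pH_{ijkl}=2P^{ijkl}\partial_iH_{pjkl}$. Write $P\cdot H$ for the full contraction. Using $\partial_px^p=4$ and integrating by parts twice,
\[
4\int\phi\,P\cdot H=-\int x^p\partial_p\phi\;P\cdot H+2\int\phi\,P\cdot H+2\int x^p\partial_i\phi\,P^{ijkl}H_{pjkl}.
\]
This says that $\int Y_{\phi,P}(\D k)=0$, which is the first claim.

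The tensor $H$ of the second claim has no Weyl or scalar part, so $P\cdot H=0$. Its radial sectional curvatures are $-4\mu|x|^{-4}$. With $n=x/|x|$, this gives
\[
Y_{\phi,P}(H)=2\mu|x|^{-3}\phi'\,Ric_P(n,n)=\tfrac12R_P\,\mu|x|^{-3}\phi',
\]
and it remains to integrate.
\end{proof}

\begin{proof}[Proof of the Proposition]
1) \emph{The chart stays accurate.} By Proposition \ref{prop:plain}, $\int_J\!\int\omega|h|^2\le Cr^4$. Consider a point of the chart, with $|x|=s$. As long as $\rho_t\approx s$ at this point, \eqref{eq:interp} gives for $j\le4$
\[
s^j|\nabla^jh|\le Cs^{2\theta-4}\Bigl(\varpi(s/r)^{-1}\int\omega|h|^2dv\Bigr)^{\theta/2},
\]
and the same bound holds for $|\partial_t\log\ell_t|$ by \eqref{eq:loop}. By H\"older's inequality, the time integral of the right-hand side is at most
\[
Cs^{2\theta-4}r^4\varpi(s/r)^{-\theta/2}\le Cr^{17/10}.
\]
So $\rho_t\approx s$ throughout $J$, and \eqref{eq:rchart} persists with $2r^{3/2}$.

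In particular $|Rm|\le Cr^{3/2}|x|^{-2}$ on the chart. The projection of $Q$ onto the Weyl and scalar parts for $g_t$ differs from $Q$ by $O(r^{3/2})$, in the scale invariant $C^2$ norm.

\medskip
\noindent2) \emph{The relative energy is coercive.} Let $Q^\alpha=\hat W+\alpha\hat S$ and $Y=\pout Y_{\pin,Q^\alpha}$. We regard $Y$ as a contravariant tensor which does not depend on time, and set
\[
\E(t)=\int\omega\bigl(\en-2Y(Rm)\bigr)dv_{g_t}+\int\omega\psi^2\langle Q^\alpha,Q\rangle\,dx .
\]
Assume for the moment that $\lambda_t\le r^2$. We claim that
\begin{equation}\label{eq:coercive}
c\Bigl(\int\omega|\Phi-\psi Q|^2dv+\lambda_t^2\Bigr)-C_Kr^{41/10}\le\E\le C\Bigl(\int\omega|\Phi-\psi Q|^2dv+\lambda_t^2\Bigr)+C_Kr^{41/10}.
\end{equation}

Write $Y(Rm)=\psi\langle Q^\alpha,Rm\rangle+Y'(Rm)$. The form $Y'$ is bounded, and supported in the annuli $A^\pm$ where $\pin$ varies. Without $Y'$, we can complete the square in $\E$, and we obtain a quantity comparable to $\int\omega|\Phi-\psi Q|^2dv$. The error is at most
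\[
Cr^{3/2}\int\omega\psi\,(1+|Rm|)\,dv\le Cr^5 .
\]

To evaluate the term with $Y'$, we apply Proposition \ref{prop:expansion} to $g_t$. Near $A^\pm$, the chart that it provides and the chart $x$ are both $o(1)$-isometric. So they differ by a map close to a rigid motion. This motion is close to a rotation, because $\Gamma$ fixes no nonzero vector. Hence, on $A^\pm$,
\[
Rm=-\nabla^2(\mu_\pm|x|^{-2})\wedge dx^2+o\bigl(|\mu_\pm||x|^{-4}\bigr)+O\bigl(C_Kr^{19/10}|x|^{-2}\bigr).
\]
Since $\omega=1$ there, Lemma \ref{lem:poho} gives
\[
-2\int_{A^\pm}\omega\,Y'(Rm)\,dv=\bigl(-\alpha\hat R_\pm\mathrm{Vol}(\Sigma)+o(1)\bigr)\mu_\pm+O\bigl(C_Kr^{41/10}\bigr).
\]
As $\hat R_\pm\le-6\kappa^2$, the bounds on $\mu_\pm$ prove \eqref{eq:coercive}. This is the only place where the sign of $\hat R$ matters.

\medskip
\noindent3) \emph{Evolution of the relative energy.} By \eqref{eq:var} and the variation of $Rm$,
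\[
\E'\le-\frac12\int\omega|h|^2+2\int\bigl\langle[\D^*,\omega](\Phi^\alpha-Y),h\bigr\rangle+C\int\omega|h|\bigl(|\D^*Y|+|Y||Rm|\bigr).
\]
By Lemma \ref{lem:poho} and step 1, $|\D^*Y|+|Y||Rm|\le Cr^{3/2}|x|^{-2}$ where $\pout=1$. Where $\pout$ varies, this quantity is at most $C|x|^{-2}$ and $\omega\le Cr^{1/2}$. So its squared $L^2(\omega\,dv)$ norm is at most $Cr^{1/2}$. On $\{\rho\ge cr\}$ the same bound holds for $\LL$ applied to the projection of $\psi Q$.

On the support of $\nabla\omega$ we have $Y=\psi Q^\alpha$. The estimate \eqref{eq:comm} only involves $\LL f$ on $\{\rho\ge cr\}$, and we apply it to $f=\Phi-\psi Q$, with $Q$ projected. Using \eqref{eq:coercive}, we obtain
\[
\E'+\frac14\int\omega|h|^2dv\le Cr^{-4}\E+C_Kr^{1/10}.
\]
We have $\E(t_0)\le C\epsilon^2r^4$. So Gronwall's lemma and \eqref{eq:coercive} give the desired estimate as long as $\lambda_t\le r^2$.

If $\epsilon$ is below a fixed constant, this estimate gives $\lambda_t\le C\epsilon r^2$, which is much smaller than $r^2$. As $\lambda_t$ is comparable to the continuous function $\min\ell_t$, the assumption $\lambda_t\le r^2$ then holds on all of $J$. For larger $\epsilon$, the same argument applies with the assumption $\lambda_t\le C'r^2$ for a large constant $C'$. This changes only the constants $C_K$, in Proposition \ref{prop:expansion} and above.
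\end{proof}

\section{Decay of the excess}

\begin{prop}\label{prop:step}
There are constants $0<\sigma_0<\sigma_1\le2^{-50}$ and $C_2$ such that the following holds for all $K$ and $n\geq50$, and all $r$ small in terms of $K$ and $n$.

Assume the hypotheses of Proposition \ref{prop:relative}, with $r^{1/50}\le\epsilon\le r^{1/n}$, and assume that the flow exists on all of $J$. Then there are a time $t_1\in[t_0,t_0+\frac12c_0r^4]$, a ratio $\sigma\in[\sigma_0,\sigma_1]$, a $\sigma r$-chart and a constant tensor $Q'=\hat W'+\hat S'$ such that $g_{t_1}$ has excess at most $\epsilon/2$ at scale $\sigma r$ relative to $Q'$. On each side,
\[
|\hat R'-\hat R|+\bigl||\hat W'|-|\hat W|\bigr|\le C_2\epsilon .
\]
\end{prop}

The conclusion does not include \eqref{eq:adm} for $Q'$. We will check it when we iterate.

By Proposition \ref{prop:relative}, we can choose $t_1$ in the first half of $J$ such that $g=g_{t_1}$ satisfies
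\begin{equation}\label{eq:good}
\int\omega_r|h|^2dv\le C\epsilon^2,\qquad\int\omega_r|\Phi-\psi Q|^2dv\le C\epsilon^2r^4,\qquad\lambda\le r^2 .
\end{equation}
Proposition \ref{prop:decay} then gives
\begin{equation}\label{eq:core}
\nn\Phi_{L^2(\rho\le s)}\le Crs\qquad\text{for }s\le r .
\end{equation}
The rest of the proof concerns this single metric. We argue along an arbitrary sequence of such metrics with $r\to0$, and pass to subsequences freely. We first show that the neck is very thin.

\begin{lem}\label{lem:thin}
For small $r$, we have $\lambda<r^3$.
\end{lem}
\begin{proof}
Suppose that $\lambda\ge r^3$ along a sequence. By \eqref{eq:core} and Proposition \ref{prop:liouville}, the metrics $\lambda^{-2}g$, based at the centre of the neck, converge to a Schwarzschild quotient. We normalize the limit so that it is $ds^2+(1+s^2)g_\Sigma$. Let $A$ be a fixed piece $\{|\tau|\le10\}$ of the neck.

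We first locate the values of $R$ on $A$. The function $f=\mathrm{dist}(R,I)$ is a convex function of $R$, so $\Delta f\ge-C|h|$ weakly. By \eqref{eq:good}, $\nn f_{L^2(\rho\le r)}\le C\epsilon r^2$.

The metric $g_\lambda$ is scalar-flat and conformal to $g_c$, so it satisfies a Euclidean Sobolev inequality, with a constant independent of $\lambda$. The same is then true of $g$ on $N_1$. Finitely many steps of Moser's iteration give, for each $p<\infty$,
\[
\nn f_{L^p(\rho\le r/2)}\le C_pr^{4/p}\bigl(r^{-2}\nn f_{L^2(\rho\le r)}+\nn h_{L^2(\rho\le r)}\bigr)\le C_p\epsilon r^{4/p}.
\]
The $L^p$ average of $f$ over $A$ is thus at most $C_p\epsilon(r/\lambda)^{4/p}\le C_pr^{1/n-8/p}$. This tends to zero for $p>8n$. Hence the functions $R$, which we do not rescale, converge weakly in $L^2$ on $A$ to a function $R_\infty$ with values in $I$.

Next we test the equation. By \eqref{eq:core}, \eqref{eq:interp} and Lemma \ref{lem:chart}, we can write $g=u^2(g_c+k)$ on $A$, with $|k|_{C^2}\le C(\lambda r)^\theta$. For a fixed function $\phi(\tau)$ with compact support in $A$, let
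\[
\Theta=\lambda^{-2}\phi(\tau)\,u^2d\tau^2 .
\]
Its $L^2$ norm is bounded, so $\int\langle h,\Theta\rangle dv\to0$ by \eqref{eq:good}.

The metrics $g_c+\beta\phi\,d\tau^2$ are conformally flat for all small $\beta$. So the variation of the Weyl tensor at $g_c+k$ in the direction $\phi\,d\tau^2$ is $O(|k|_{C^2})$. Since $\F_W$ is conformally invariant,
\[
\Bigl|\int\langle\B W,\Theta\rangle dv\Bigr|\le C\lambda^{-2}\nn W_{L^2(A)}|k|_{C^2}\le C\lambda^{\theta-1}r^{1+\theta}\le Cr^{4\theta-2}\to0 .
\]
It follows that $\int\langle\nabla^2R-\Delta R\,g-R\,\rst,\Theta\rangle dv\to0$.

We move the derivatives onto $\Theta$ and pass to the limit. Let $\bar R(s)$ be the mean of $R_\infty$ over the cross-section. The limit metric has $Ric(\partial_s,\partial_s)=-3(1+s^2)^{-2}$. As $\phi$ is arbitrary, we find
\[
s(1+s^2)\,\bar R'=\bar R
\]
in the sense of distributions. For $s>0$, $\bar R$ is therefore a multiple of $s/\sqrt{1+s^2}$. This contradicts $\bar R\le-6\kappa^2$.
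\end{proof}

\begin{proof}[Proof of the Proposition]
1) \emph{A linear limit.} On each side, lift to $\R^4$ and set $y=x/r$ and $f=(\Phi-Q)/\epsilon$. Let $\LL_0$ be the Euclidean operator. By \eqref{eq:rchart}, we have $|x|^j|\partial^j\Phi|\le Cr^{-7/10}$ for $j\le2$, and hence
\[
|\LL_0(\Phi-Q)|\le C|h|+Cr^{4/5}|x|^{-2}.
\]
For the same reason, projecting $\Phi$ onto the Euclidean Weyl and scalar parts changes $f$ by $o(1)$. By \eqref{eq:good}, both $f$ and $\LL_0f$, with derivatives now taken in $y$, are bounded by $C$ in $L^2(dy)$ on $\{\frac12r^{1/10}\le|y|\le2\}$.

Let $\delta=r^{1/10}$, which is the radius at which $\pin$ varies. By \eqref{eq:core}, the $L^2$ norm of $f$ on the support of $\nabla\pin$ is at most $C\delta/\epsilon$. For a test function $\varphi$ on the ball $B_2$,
\[
\nn{[\LL_0^*,\pin]\varphi}_{L^2}\le C\nn{\nabla\varphi}_{L^4}+C\delta^{-1/2}\nn\varphi_{L^8}\le C\delta^{-1/2}\nn\varphi_{H^2}.
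\]
Since $\delta^{1/2}/\epsilon\le r^{3/100}$, the commutator $[\LL_0,\pin]f$ tends to zero in $H^{-2}(B_2)$.

Thus $\LL_0(\pin f)$ converges strongly in $H^{-2}(B_2)$ to an element of $L^2$ of norm at most $C$. We now use the interior estimate
\[
\nn v_{L^2(B_1)}\le C\nn{\LL_0v}_{H^{-2}(B_2)}+C\nn v_{H^{-1}(B_2)}
\]
and Rellich's theorem. They show that $\pin f$ converges strongly in $L^2(B_1)$ to a limit $f_\infty$. This limit is $\Gamma$-invariant, and $\nn{f_\infty}_{H^2(B_1)}\le C$.

\medskip
\noindent2) \emph{Choice of the scale.} Let $q(\sigma)$ be the mean of $f_\infty$ over $B_\sigma$. Since $H^2\subset L^{16}$, we have $|q(\sigma)|\le C\sigma^{-1/4}$. Let
\[
\mathrm{osc}(\sigma)=\sigma^{-4}\int_{B_1}\varpi(|y|/\sigma)\,|f_\infty-q(\sigma)|^2dy .
\]
The Poincar\'e inequality on dyadic balls gives
\[
\mathrm{osc}(\sigma)\le C\sum_{k\ge0,\ 2^k\sigma\le2}2^{-k/2}(2^k\sigma)^{-2}\int_{B_{2^k\sigma}\cap B_1}|\nabla f_\infty|^2 .
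\]
By Hardy's inequality, it follows that
\[
\int_0^1\mathrm{osc}(\sigma)\frac{d\sigma}\sigma\le C\int_{B_1}\frac{|\nabla f_\infty|^2}{|y|^2}\le C .
\]
We add the contributions of the two sides. For any $\sigma_0<\sigma_1$ there is then $\sigma\in[\sigma_0,\sigma_1]$ with $\mathrm{osc}(\sigma)\le C/\log(\sigma_1/\sigma_0)$. Set $Q'=Q+\epsilon q(\sigma)$.

We estimate $\epsilon^{-2}(\sigma r)^{-4}\int\omega_{\sigma r}|\Phi-\psi Q'|^2dv$ on three regions.
\begin{itemize}
\item Between the two annuli $\{|x|=r^{11/10}\}$, the contribution is $o(1)$ by \eqref{eq:core}.
\item On $\{r^{11/10}\le|x|\le r\}$, it is at most $C\,\mathrm{osc}(\sigma)+o(1)$.
\item On the remaining region $\omega_{\sigma r}\le C\sigma^5\omega_r$. By \eqref{eq:good}, the contribution is at most $C\sigma(1+|q(\sigma)|^2)\le C\sigma^{1/2}$.
\end{itemize}
None of these constants depends on $K$ or $n$. We choose $\sigma_1\le2^{-50}$, and then $\sigma_0$, so that the sum is less than $1/8$ for small $r$.

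\medskip
\noindent3) \emph{The new chart.} By Lemma \ref{lem:thin}, $\lambda<r^3\le(\sigma r)^{5/2}$. The charts $x'$ given by Proposition \ref{prop:expansion} restrict to a $\sigma r$-chart, because on its domain their error is $O(C_Kr^{171/100})$.

Both $x$ and $x'$ are isometric up to $O(r^{3/2})$ in the scale invariant $C^1$ norm. So the Hessian of the transition map is $O(r^{3/2}/|x|)$, and its differential is a constant orthogonal matrix up to $O(r)$. Hence $Q'$ is within $O(r)$ of a tensor which is constant in the chart $x'$. After averaging, this tensor is $\Gamma$-invariant.

Replacing $Q'$ by this tensor, and $\psi$ by the cut-off function of scale $\sigma r$, costs $O(r^{41/10})$ in the integral. So the new excess is at most $\epsilon/2$. The last assertion holds with $C_2=C\sigma_0^{-1/4}$.
\end{proof}

\section{Proofs of the main theorems}

\paragraph{Proof of Theorem \ref{thm:neck}}
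1. Choose $n\ge50$ with $2^{-n}\le\sigma_0$, and let $K=C_3\sigma_0^{-2}$, where $C_3$ is a large constant. Choose $r_0$ so small that Proposition \ref{prop:step} applies to all $r\le r_0$, and that
\[
c_0r_0^4<\min(t_*,T_0),\qquad2C_2r_0^{1/50}<\min(1,6\kappa^2).
\]
Let $\epsilon_j=2^{-j}r_0^{1/50}$.

Take $\lambda_0$ small and $g_0$ close to $g^{\lambda_0}$. Since $\Phi_{g_0}$ is bounded on $N_2$, Proposition \ref{prop:expansion} provides an $r_0$-chart. By \eqref{eq:initial}, $g_0$ has excess at most $\epsilon_0$ at scale $r_0$, relative to $\hat W=0$ and $\hat R=-12\kappa^2$.

Suppose that $T>c_0r_0^4$. Starting from $t_0=0$, we construct times $t_j$ and scales $r_j$ such that $g_{t_j}$ has excess at most $\epsilon_j$ at scale $r_j$, and
\[
\sigma_0r_j\le r_{j+1}\le\sigma_1r_j,\qquad t_j\le t_{j+1}\le t_j+\tfrac12c_0r_j^4 .
\]
The windows $J_j=[t_j,t_j+c_0r_j^4]$ are nested, so the flow exists on all of them. We check the hypotheses of Proposition \ref{prop:step} at step $j$.
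\begin{itemize}
\item Since $2^{-nj}r_0\le r_j\le2^{-50j}r_0$, we have $r_j^{1/50}\le\epsilon_j\le r_j^{1/n}$.
\item The total change of $\hat R$ and $|\hat W|$ is at most $2C_2\epsilon_0$, so \eqref{eq:adm} holds.
\item Let $t\in J_j$. For $s\ge r_0$, Proposition \ref{prop:plain}, applied from time $0$ at scale $\min(s,1/10)$, gives $\nn\Phi_{L^2(\rho\le s)}\le Cs^2$. For $i\le j$, the same proposition applied on $J_i$ gives $\nn\Phi_{L^2(\rho\le r_i)}\le Cr_i^2$. As $r_{i+1}\ge\sigma_0r_i$, the metric $g_t$ satisfies $(M_{K,r_j})$.
\end{itemize}
So the construction never stops, and $\lambda_{t_j}\le r_j^{5/2}\to0$. At the centre of a neck, $|Rm|\ge c\lambda^{-2}$. The curvature is therefore unbounded on the compact interval $J_0\subset[0,T)$, which is absurd. Hence $T\le c_0r_0^4<T_0$.

\medskip
\noindent2. Since $T<t_*$, Proposition \ref{prop:persist} applies on all of $[0,T)$, and \eqref{eq:outer} gives the second assertion.

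\medskip
\noindent3. By \cite[Theorem 1.7]{Bou}, at a finite maximal time either the curvature is unbounded or the injectivity radius has infimum zero. In both cases, Proposition \ref{prop:persist} forces $\liminf_{t\to T}\lambda_t=0$. Then \eqref{eq:loop} gives $\lambda_t^4\le C(T-t)$.

Since $\int_0^T\nn h_{L^2}^2dt<\infty$, there are times $t_i\to T$ with $(T-t_i)\nn h_{L^2}^2\to0$. At these times $\lambda^2\nn h_{L^2}\to0$. So we can choose $r_i\le1$ with $\lambda_{t_i}/r_i\to0$ and $r_i^2\nn h_{L^2}\to0$. By Proposition \ref{prop:decay}, $\nn\Phi_{L^2(\rho\le a\lambda_{t_i})}\to0$ for every $a$. A subsequence of the rescaled necks converges, and Proposition \ref{prop:liouville} identifies the limit, up to a constant factor. \qed

\paragraph{Proof of Theorem \ref{thm:main}}
The group $SO(3)$ acts by conjugation on the unit sphere $S^4$ of traceless symmetric $3\times3$ matrices. A matrix with distinct eigenvalues has orbit $SO(3)/(\mathbb Z_2\times\mathbb Z_2)=S^3/Q_8$. This orbit is a two-sided hypersurface of $S^4$, and so it embeds with a collar in $\R^4$.

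With $\Gamma=Q_8$, the ball $D$ therefore contains a copy of $N_3$. Extend \eqref{eq:data} to a metric equal to $\bar g$ outside $D$, and apply Theorem \ref{thm:neck}. \qed

\paragraph{Proof of Corollary \ref{cor:dense}}
Fix an embedding $N_3\subset\R^4$, and an extension of \eqref{eq:data} which is Euclidean outside a compact set. Near the neck $|Rm|\le C(1+\lambda_0^2\rho^{-4})$, so the energy of this metric is bounded independently of $\lambda_0$.

Flatten $\bar g$ in a very small ball, which changes its distance function and its energy arbitrarily little. Insert a scaled-down copy of the above metric in the flat part. After rescaling the result so that $N_3$ has its original size, Theorem \ref{thm:neck} applies. Since $\F_{Rm}$ is scale invariant and $T_0$ is arbitrary, the corollary follows. \qed

\paragraph{Proof of Corollary \ref{cor:small}}
Let $\Gamma$ be cyclic of order $k\ge4$. Extend \eqref{eq:data} to a warped product on $\Sigma\times S^1$. Outside $N_1$, we can take the warping function bounded in $C^2$ and bounded from below, uniformly in $\kappa,\lambda_0\le1$. The lift to $S^3\times S^1$ then has energy bounded by an absolute constant. So the metric itself has $\F_{Rm}\le C/k$, with $C$ independent of $k$, and we apply Theorem \ref{thm:neck} with $\alpha=1$. \qed

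\section{Appendix}

\subsection{Conformal charts}

\begin{lem}\label{lem:chart}
Let $\hat g$ be a metric on $\Sigma\times\mathcal I$, where $\mathcal I$ is an interval, which is $C\eta$-close to $g_c$ in $C^{20}$. Let $w(\tau)$ be the $C^{15}$ norm of its Weyl tensor on $\Sigma\times[\tau-5,\tau+5]$, and let $\mathcal I'$ be $\mathcal I$ shortened by $5$ at each finite end.

Then there is an embedding $F:\Sigma\times\mathcal I'\to\Sigma\times\R$ such that
\[
F_*\hat g=e^{2f}(g_c+k),\qquad|f|_{C^8}\le C\eta,\qquad|k|_{C^8}\le Cw .
\]
On each piece of unit length, $F$ is $C\eta$-close in $C^{9}$ to an isometry of $g_c$.
\end{lem}
\begin{proof}
We lift to $S^3\times\mathcal I$ and use the standard tractor bundle $\mathcal T=\R\oplus TM\oplus\R$ of \cite{BEG}. It has a Lorentzian metric, a compatible connection, and a null section $X$ with $|\nabla_vX|^2=\hat g(v,v)$. Its curvature consists of the Weyl tensor and the Cotton tensor, which is a multiple of the divergence of $W$. So the curvature is $O(w)$.

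For $g_c$, there is a parallel $\Gamma$-equivariant isometric trivialization $u_0:\mathcal T\to\R^{1,1}\oplus\R^4$. It sends $X$ to $(\cosh\tau,\sinh\tau,\xi)$, where $\xi\in S^3$.

Consider a piece $S^3\times[j-2,j+2]$, translated so that $j=0$. Starting from the values of $u_0$ at the two poles of $S^3\times\{0\}$, use parallel transport along the meridians and then along the $\tau$-lines. This gives trivializations over two overlapping caps. They are $C\eta$-close to $u_0$, and parallel up to $O(w)$. The overlap is connected, so on it they differ by a constant matrix up to $O(w)$. Correcting one of them by this matrix and interpolating, we get a trivialization $u_j$ of the whole piece with the same two properties.

Averaging over $\Gamma$ makes $u_j$ equivariant. The metric that it induces on $\R^6$ is $\Gamma$-invariant, and constant up to $O(w)$. We compose $u_j$ with a constant equivariant matrix close to the identity, and then with a pointwise correction of size $O(w)$, to make it isometric.

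On overlaps, $u_{j+1}u_j^{-1}$ is within $O(w)$ of a constant Lorentz transformation which commutes with $\Gamma$ and is close to a translation of the cylinder. The fixed space of $\Gamma$ is $\R^{1,1}$, so this transformation preserves the splitting $\R^{1,1}\oplus\R^4$ and acts as an isometry of $g_c$. We compose with these isometries successively and interpolate. This gives a global equivariant isometric trivialization $u$ with $u^{-1}\nabla u=O(w)$.

Write $u(X)=e^{f}(\cosh\tilde\tau,\sinh\tilde\tau,\tilde\xi)$, and set $F=(\tilde\xi,\tilde\tau)$. The identity $|\nabla_vX|^2=\hat g(v,v)$ gives $e^{2f}F^*g_c=\hat g+O(w)$. The map $F$ is equivariant and close to an isometry on each piece, and $\tilde\tau$ increases with $\tau$. So it descends to an embedding. All the estimates hold with the stated number of derivatives, since the construction only involves parallel transport and fixed cut-off functions.
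\end{proof}

\subsection{Local smoothing}

The following lemma is a localization of the estimates of \cite[Section 6]{Bou}, by the cut-off method of Kuwert and Sch\"atzle \cite{KS}. Related estimates are proved in \cite{Str16}.

\begin{lem}\label{lem:smooth}
Let $g_t$ solve $(E^\alpha)$ on $[t_1-\bar t,t_1]$, with $\bar t\le1$. Let $D=B_{g_{t_1}}(y,1)$, and assume that the injectivity radius of $g_{t_1}$ is at least $c$ on $D$. Assume that $|\nabla^jRm|\le C$ on $D\times[t_1-\bar t,t_1]$ for $j\le m-2$. Assume also either that $\bar t\ge c$, or that $|\nabla^jRm|\le C$ on $D$ at time $t_1-\bar t$ for $j\le m+20$.

Then $|\nabla^jRm|(y,t_1)\le C'$ for $j\le m+10$.
\end{lem}
\begin{proof}
The metrics are uniformly equivalent in $C^2$ on $D$. So a fixed cut-off function $\phi$ supported in $D$ has bounded gradient and Hessian. By \cite[Sections 3 and 9]{Bou}, up to terms $\nabla^2Rm*Rm+\nabla Rm*\nabla Rm+Rm*Rm*Rm$,
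\[
\partial_tRm=-\tfrac12\Delta^2Rm+b_\alpha(\nabla^2\Delta R)\wedge g,\qquad\partial_tR=-\tfrac\alpha2\Delta^2R,
\]
where $b_\alpha$ is a constant.

For $1\le k\le m+13$, let
\[
G_k=\int\phi^{2k+8}\bigl(|\nabla^kRm|^2+\Lambda|\nabla^kR|^2\bigr)dv .
\]
If $\Lambda$ is large, the dissipation of $R$ absorbs the term containing $b_\alpha$. In each nonlinear term of the equation for $\nabla^kRm$, all factors but one have order at most $m-2$ and are bounded. We integrate by parts twice, and interpolate the intermediate derivatives between the orders $0$ and $k+2$. This gives
\[
G_k'+c\int\phi^{2k+8}|\nabla^{k+2}Rm|^2dv\le C .
\]
By the same interpolation, $G_k'\le C-cG_k^{1+2/k}$. So $G_k(t_1)$ is bounded both by $C(1+\bar t^{-k/2})$ and by $G_k(t_1-\bar t)+C$. The Sobolev inequality on $D$ concludes the proof.
\end{proof}

\begin{thebibliography}{Str13b}
\bibitem[BEG94]{BEG} T. N. Bailey, M. G. Eastwood and A. R. Gover, \emph{Thomas's structure bundle for conformal, projective and related structures}, Rocky Mountain J. Math. 24 (1994).
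\bibitem[Bou10]{Bou} V. Bour, \emph{Fourth order curvature flows and geometric applications}, arXiv:1012.0342.
\bibitem[CDY92]{CDY} K.-C. Chang, W.-Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).
\bibitem[Der83]{Der} A. Derdzi\'nski, \emph{Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983).
\bibitem[GV16]{GV} M. Gursky and J. Viaclovsky, \emph{Critical metrics on connected sums of Einstein four-manifolds}, Adv. Math. 292 (2016).
\bibitem[Ham97]{Ham} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).
\bibitem[KS02]{KS} E. Kuwert and R. Sch\"atzle, \emph{Gradient flow for the Willmore functional}, Comm. Anal. Geom. 10 (2002).
\bibitem[Lai26]{Lai} M. Lai, \emph{Normalized Weyl energy and the differential topology of four-manifolds}, arXiv:2611.30761.
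\bibitem[Nev13]{Nev} A. Neves, \emph{Finite time singularities for Lagrangian mean curvature flow}, Ann. of Math. 177 (2013).
\bibitem[Ope26]{OAI} OpenAI, \emph{A finite-time singularity of Calabi flow on projective space}, preprint (2026), github.com/openai/math.
\bibitem[Str08]{Str08} J. Streets, \emph{The gradient flow of $\int_M|Rm|^2$}, J. Geom. Anal. 18 (2008).
\bibitem[Str13a]{Str13a} J. Streets, \emph{The long time behavior of fourth order curvature flows}, Calc. Var. Partial Differential Equations 46 (2013).
\bibitem[Str13b]{Str13b} J. Streets, \emph{Collapsing in the $L^2$ curvature flow}, Comm. Partial Differential Equations 38 (2013), arXiv:1201.1266.
\bibitem[Str16]{Str16} J. Streets, \emph{A concentration-collapse decomposition for $L^2$ flow singularities}, Comm. Pure Appl. Math. 69 (2016), arXiv:1311.0961.
\bibitem[Top04]{Top} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).
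\bibitem[Wal19]{Wal} A. Waldron, \emph{Long-time existence for Yang--Mills flow}, Invent. Math. 217 (2019).
\end{thebibliography}

\end{document}
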